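\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\An}{\mathbb{A}}

\begin{document}
\title[The Global Schr\"odinger Maximal Estimate at the Critical Index]{The Global Schr\"odinger Maximal Estimate at the Critical Index, with Real and Complex Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge3$, the Schr\"odinger maximal operator over $0<t<1$ is shown to be bounded from $H^s(\R^n)$ into $L^2(\R^n)$ exactly when $s\ge n/(n+1)$. The new case is that of equality. The corresponding problem for complex time is also settled, critical index included. The proof starts from a local estimate for a single frequency, taken from a recent preprint of OpenAI. The main step is an inverse theorem for that estimate, with no $\epsilon$-loss: it can be close to sharp only if the graph of the linearising time function concentrates near a hyperplane. Different frequencies require incompatible hyperplanes, and this allows them to be summed in $\ell^2$.
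\end{abstract}
\maketitle

\section{Introduction}
For $f\in\mathcal S(\R^n)$, put
\[
S^tf(x)=\int_{\R^n}\widehat f(\xi)e^{it|\xi|^2}e^{ix\cdot\xi}\,d\xi,\qquad S^*f=\sup_{0<t<1}|S^tf|,\qquad s_n=\frac n{2(n+1)}.
\]
Up to normalisation, $S^tf$ solves the free Schr\"odinger equation with data $f$. Carleson asked for which $s$ the solution converges almost everywhere to its data whenever $f\in H^s$. The answer is $s\ge s_n$. On the line this is due to Carleson \cite{Ca} and Dahlberg and Kenig \cite{DK}. For $n\ge2$, necessity was proved by Bourgain \cite{Bo}, and sufficiency of $s>s_n$ by Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ}. The case $s=s_n$ is the subject of two recent preprints of OpenAI \cite{O1,O2}.

These results concern $S^*f$ on bounded sets. The global estimate
\begin{equation}\label{global}
\|S^*f\|_{L^2(\R^n)}\lesssim\|f\|_{H^s(\R^n)}
\end{equation}
needs twice as many derivatives: it holds for $s>2s_n$ and fails for $s<2s_n$. This was shown by Vega \cite{Ve} for $n=1$. For $n\ge2$ it follows from the local results by a theorem of Rogers \cite{Ro}. These arguments leave the index $2s_n$ undecided.

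Sj\"olin \cite{Sj} introduced operators which lie between the heat and Schr\"odinger flows,
\[
P^t_\gamma f=S^{t+it^\gamma}f,\qquad P^*_\gamma f=\sup_{0<t<1}|P^t_\gamma f|.
\]
After partial results in \cite{Sj,SS}, Bailey \cite{Ba} found the critical index for $P^*_\gamma$ on the line. He singled out boundedness at the critical index as an open question, for both real and complex time. Convergence of $P_\gamma^tf$ in higher dimensions has been studied by Wang and Wang \cite{WW}. The present paper answers the endpoint question in all dimensions $n\ge3$.

\begin{thm}\label{main}
Let $n\ge3$. Then \eqref{global} holds if and only if $s\ge\frac n{n+1}$.
\end{thm}

\begin{thm}\label{complex}
Let $n\ge3$ and $1<\gamma<\infty$. Then $\|P^*_\gamma f\|_{L^2(\R^n)}\lesssim\|f\|_{H^s(\R^n)}$ if and only if $s\ge\frac n{n+1}\big(1-\frac1\gamma\big)$.
\end{thm}

Both theorems rely on the following weak type estimate, on which the convergence theorem of \cite{O2} is based (see Section 1.2 there). It is the only result used here that is quoted from a preprint.

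\begin{thmA}[OpenAI \cite{O2}]
Let $n\ge3$. There is $p>2$ such that
\[
\Big\|\sup_{0<t<1/N}|S^tf|\Big\|_{L^{p,\infty}(B)}\lesssim N^{s_n}\|f\|_2
\]
for every $N\ge1$, every unit ball $B$, and every $f$ with $\widehat f$ supported where $|\xi|\sim N$.
\end{thmA}

Rescaling Theorem A and using the triangle inequality gives \eqref{global} only with the Besov space $B^{2s_n}_{2,1}$ on the right. In the local problem, the frequency $N$ acts on time intervals of length $1/N$, and the frequencies are summed in \cite{O2} by means of a tree of such intervals. In the global problem all frequencies act on the whole of $(0,1)$. To separate them, one needs to know when Theorem A is nearly sharp. Write
\[
Ef(x,t)=\int f(\xi)e^{i(x\cdot\xi+t|\xi|^2/2)}\,d\xi,\qquad \UU=[-\tfrac12,\tfrac12)^n,\qquad \An=\{\tfrac1{10}\le|\xi|\le\tfrac25\}.
\]

\begin{thm}\label{inverse}
Let $n\ge3$. There is $c>0$ with the following property. Let $R\ge1$, let $Y$ be a measurable subset of a cube of side $R$ in $\R^n$, and let $t:Y\to[0,R]$ be measurable. Put
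\[
D=\sup_{|\omega|=1,\ |b|\le n,\ y\in\R}R^{-n}\big|\{x\in Y:|x\cdot\omega+b\,t(x)-y|\le R^{1-c}\}\big|.
\]
Then, for every $f$ supported in $\An$,
\[
\|Ef(x,t(x))\|_{L^2(Y)}\lesssim R^{s_n}(D^c+R^{-c})\|f\|_2.
\]
\end{thm}

The absence of a factor $R^\epsilon$ is essential, because the theorem is applied with $D$ a small constant.

The analytic part of the proof adapts the broad--narrow iteration of Du and Zhang \cite{DZ}, which goes back to Bourgain and Guth \cite{BG}. It is written in a weighted form similar to that of \cite{CIW}. The overall geometric plan also appears in \cite{O2}: obtain a power saving for transverse waves, and show that the remaining waves matter only near flat plates. That paper also uses He's projection theorem \cite{He}. The versions needed here are proved in full, without polynomial partitioning. The plates of Section \ref{flatsec} are relatives of the grains of Katz, \L aba and Tao \cite{KLT}, and the selection by density in Section \ref{sumsec} is in the spirit of Fefferman \cite{Fe}.

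Section \ref{possec} reduces the positive results to one lemma, which is proved in Section \ref{lemsec}. Necessity is treated in Section \ref{negsec}, and Section \ref{remsec} contains further remarks. A decoupling lemma is proved in an appendix.

\section{Proof of Boundedness at the Critical Index}\label{possec}
A \emph{strip} of half-width $\rho$ is a set $\{\xi:|\xi\cdot\omega-b|\le\rho\}$ with $|\omega|=1$. The next lemma says that the estimate of Du and Zhang improves by a power once a few thin strips of frequencies are removed. It does not use Theorem A.

\begin{lemma}\label{key}
Let $n\ge2$. There is $c_0\in(0,\frac14]$ such that for each $\epsilon>0$ there is $c>0$ with the following property. Let $m$ be a measure on a ball of radius $O(R)$ about the origin of $\R^{n+1}$, with $m(B(z,r))\le r^n$ for all $z$ and all $r\ge1$. Then there are at most $R^\epsilon$ strips of half-width $R^{-c_0}$ such that
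\[
\|Ef\|_{L^2(m)}\lesssim_\epsilon R^{s_n-c}\|f\|_2
\]
for every $f$ that is supported in $\UU$ and vanishes on these strips.
\end{lemma}

The lemma is assumed for the rest of this section.

\subsection{Proof of Theorem \ref{inverse}}
Assume that $R$ is large and that the cube is centred at the origin. Put $Tf(x)=Ef(x,t(x))$ and $\vartheta=\frac12-\frac1p$. Rescaling Theorem A and applying H\"older's inequality gives, for $Z\subset Y$ and $f$ supported where $|\xi|\sim1$,
\begin{equation}\label{small}
\|Tf\|_{L^2(Z)}\lesssim R^{s_n}(R^{-n}|Z|)^\vartheta\|f\|_2.
\end{equation}
The \emph{layers} of a strip of half-width $\rho\ge R^{-1/4}$ are the sets
\[
L_j=\{x\in Y:j\rho R\le x\cdot\omega+b\,t(x)<(j+1)\rho R\},\qquad j\in\Z.
\]
If $f$ is supported in the intersection of the strip with $\An$, then
\begin{equation}\label{layer}
\|Tf\|_{L^2(Z)}\lesssim R^{s_n}\Big(\sup_j(R^{-n}|Z\cap L_j|)^\vartheta+R^{-1}\Big)\|f\|_2.
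\end{equation}
To see this, let $\chi$ be a smooth cutoff adapted to that intersection, and put $T_jf=1_{Z\cap L_j}T(\chi f)$. The kernel of $T_jT_{j'}^*$ is an oscillatory integral whose phase has derivative $(j-j')\rho R+O(\rho R)$ in the direction $\omega$. If $|j-j'|$ exceeds a constant, each integration by parts gains a factor $\rho^2R\ge R^{1/2}$. Hence $\|\sum_jT_j\|\lesssim\sup_j\|T_j\|+R^{-1}$, and \eqref{layer} follows from \eqref{small}.

The image of Lebesgue measure on $Y$ under $x\mapsto(x,t(x))$, divided by a constant, satisfies the hypothesis of Lemma \ref{key}. Apply that lemma with $\epsilon=c_0\vartheta/16$, and put $\rho=R^{-c_0}$. This gives $M\le\rho^{-\vartheta/16}$ strips, with parameters $(\omega_i,b_i)$. Discard those that miss $\UU$, so that $|b_i|\le n$. Write $f=f_0+\sum_{i=1}^Mf_i$ with disjoint supports, where $f_i$ is supported in the $i$th strip and $f_0$ vanishes on all the strips. Lemma \ref{key} deals with $f_0$.

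Let $Y_i$ be the union of those layers of the $i$th strip that have measure at least $\rho^{1/8}R^n$. There are at most $\rho^{-1/8}$ such layers. By \eqref{layer},
\begin{equation}\label{poor}
\sum_{i=1}^M\|Tf_i\|_{L^2(Y\setminus Y_i)}\lesssim M\rho^{\vartheta/8}R^{s_n}\|f\|_2\le\rho^{\vartheta/16}R^{s_n}\|f\|_2.
\end{equation}

Join $i$ to $i'$ if $|(\omega_i,b_i)\pm(\omega_{i'},b_{i'})|\le\rho^{1/2}$ for some choice of sign, and let $\mathcal C$ range over the connected components of this graph. Suppose that $i$ and $i'$ lie in different components. Over the intersection of a layer of each, the graph of $t$ lies within $O(\rho^{1/2}R)$ of an affine subspace of dimension $n-1$. It is therefore covered by $O(\rho^{-(n-1)/2})$ balls of radius $\rho^{1/2}R$, so the intersection has measure $O(\rho^{1/2}R^n)$. Thus the union $Z$ of all such sets $Y_i\cap Y_{i'}$ satisfies
\[
|Z|\lesssim M^2\rho^{1/4}R^n\le\rho^{1/8}R^n,
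\]
and \eqref{small} gives a power saving on $Z$.

The sets $Y_{\mathcal C}=\bigcup_{i\in\mathcal C}Y_i\setminus Z$ are disjoint. With $f_{\mathcal C}=\sum_{i\in\mathcal C}f_i$, on $Y\setminus Z$ one has
\[
\Big|\sum_{i=1}^MTf_i\Big|\le\sum_{\mathcal C}1_{Y_{\mathcal C}}|Tf_{\mathcal C}|+\sum_{i=1}^M1_{Y\setminus Y_i}|Tf_i|.
\]
The second sum is bounded by \eqref{poor}. A component has at most $M$ members, so $f_{\mathcal C}$ is supported in a single strip of half-width $O(M\rho^{1/2})$, and hence in one of half-width $\rho^{1/4}$. If $c\le c_0/4$, the layers of the latter have measure at most $DR^n$. By disjointness and \eqref{layer}, the first sum has norm at most a constant times
\[
R^{s_n}(D^\vartheta+R^{-1})\Big(\sum_{\mathcal C}\|f_{\mathcal C}\|_2^2\Big)^{1/2}\le R^{s_n}(D^\vartheta+R^{-1})\|f\|_2.
\]
This proves the theorem for sufficiently small $c$. \qed

\subsection{Summation of the frequencies}\label{sumsec}
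Fix a measurable $t:\R^n\to(0,1)$. It suffices to bound $S^{t(x)}f(x)$ in $L^2$, uniformly in the function $t$. For $k\ge1$, let $\widehat{f_k}$ be the restriction of $\widehat f$ to $2^{k-4}\le|\xi|<2^{k-3}$, and put
\[
u_k(x)=|S^{t(x)}f_k(x)|,\qquad a_k=2^{2ks_n}\|f_k\|_2.
\]
The frequencies $|\xi|<\frac18$ are handled by Sobolev embedding in $t$, so the aim is to prove
\begin{equation}\label{aim}
\Big\|\sum_ku_k\Big\|_2\lesssim\Big(\sum_ka_k^2\Big)^{1/2}.
\end{equation}

Let $c$ be as in Theorem \ref{inverse}. A \emph{slab} of a dyadic cube $Q$ of side $2^k$ is a set
\[
\Sigma=\{x\in Q:|2^{-k}x\cdot\omega+b\,t(x)-y|\le2^{-ck}\},\qquad|\omega|=1,\quad|b|\le n.
\]
For $Y\subset\R^n$, let $D_k(Y)$ be the supremum of $|Y\cap\Sigma|/|Q|$ over all such $Q$ and $\Sigma$. Then
\begin{equation}\label{single}
\|u_k\|_{L^2(Y)}\lesssim\big(D_k(Y)^c+2^{-ck}\big)a_k.
\end{equation}
For $Y$ contained in one cube, this is Theorem \ref{inverse} with $R=2^{2k-1}$, after the change of variables $(x,t)\mapsto(2^{k-1}x,Rt)$. The cubes are summed as in the proof of \eqref{layer}, since the rescaled kernel of $TT^*$ decays rapidly in $|x-x'|$ when $|x-x'|\ge R$.

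Slabs of very different sizes are almost disjoint. Suppose that $|\Sigma|\ge\beta|Q|$, where $\beta$ is much larger than $2^{-ck}$. Since $0<t<1$, the quantity $2^{-k}x\cdot\omega$ varies by at most $|b|+2^{1-ck}$ on $\Sigma$. Hence $|b|\gtrsim\beta$. If $Q'\subset Q$ has side $2^{k'}$, it follows that $t$ varies by $O(\beta^{-1}(2^{k'-k}+2^{-ck}))$ on $\Sigma\cap Q'$. Consequently, every slab $\Sigma'$ of $Q'$ satisfies
\begin{equation}\label{overlap}
|\Sigma\cap\Sigma'|\lesssim\beta^{-1}(2^{k'-k}+2^{-ck'})|Q'|.
\end{equation}

Let $C_1$ be a large constant, and put $d_j=C_1(j+1)$ and $W_{k,0}=\R^n$. Suppose that sets $W_{k,j}$ with $D_k(W_{k,j})\le2^{-j}$ have been defined for $k\ge d_j$. In each cube $Q$ of side $2^k$, choose slabs one at a time, for as long as some slab contains measure at least $2^{-j-2}|Q|$ of the part of $W_{k,j}$ not yet covered. At most $2^{j+2}$ slabs are chosen in each cube. Let $\Sigma_{k,j}$ be the union of all the chosen slabs, and put
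\[
O_{k,j}=\Sigma_{k,j}\cap\bigcup_{d_j\le k'\le k-d_j}\Sigma_{k',j}.
\]
If $C_1$ is large enough, \eqref{overlap} gives
\[
|O_{k,j}\cap Q|\le C2^{3j}(2^{-d_j}+2^{-cd_j})|Q|\le2^{-j-2}|Q|.
\]
Define
\[
Y_{k,j}=(W_{k,j}\cap\Sigma_{k,j})\setminus O_{k,j},\qquad W_{k,j+1}=W_{k,j}\setminus Y_{k,j}.
\]
Then $D_k(W_{k,j+1})\le2^{-j-2}+2^{-j-2}=2^{-j-1}$, so the construction continues.

For fixed $j$, the sets $Y_{k,j}$ and $Y_{k',j}$ are disjoint when $|k-k'|\ge d_j$. By the Cauchy--Schwarz inequality and \eqref{single},
\[
\Big\|\sum_{k\ge d_j}1_{Y_{k,j}}u_k\Big\|_2^2\lesssim d_j\,2^{-2cj}\sum_ka_k^2.
\]
The square roots of these bounds are summable in $j$. For fixed $k$, the construction ends at the first $j$ with $d_j>k$, and leaves a set $W_k$ with $D_k(W_k)\le2^{1-k/C_1}$. By \eqref{single}, $\|1_{W_k}u_k\|_2\lesssim2^{-ck/C_1}a_k$, and these terms are summed by the triangle inequality. This proves \eqref{aim}, and with it the positive part of Theorem \ref{main}. \qed

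\subsection{Complex time}
For dyadic $h\le1$ and $t\in[h/2,h)$, split $f$ smoothly at $|\xi|\sim h^{-1/2}$. The contribution of the low frequencies to $P^t_\gamma f$ is bounded by a constant times the Hardy--Littlewood maximal function of $f$, uniformly in $h$.

Let $f^h$ be the high frequency part, and put $g_h=e^{(h/2)^\gamma\Delta}f^h$. Then $P^t_\gamma f^h$ is a Gaussian average of $S^tg_h$, as in the comparison lemma of \cite{Sj,Ba}. The maximal theorem and a rescaling of Theorem \ref{main} give
\[
\Big\|\sup_{h/2\le t<h}|P^t_\gamma f^h|\Big\|_2^2\lesssim\int(h|\xi|^2)^{2s_n}e^{-2(h/2)^\gamma|\xi|^2}|\widehat f(\xi)|^2\,d\xi.
\]
The sum of these weights over dyadic $h$ is $O(|\xi|^{4s_n(1-1/\gamma)})$. This proves the positive part of Theorem \ref{complex}. \qed

\section{Proof of Lemma \ref{key}}\label{lemsec}
Decoupling yields a power saving in two situations: when the relevant tubes carry little mass, and when the directions at each point lie near subspaces of low dimension. Sections \ref{transsec} and \ref{flatsec} show that these situations account for everything outside a few strips. Section \ref{ansec} converts this into an estimate for $E$.

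\subsection{Notation and a consequence of multilinear Kakeya}
Let $J$ be a fixed integer and $K$ a large power of two. Put
\[
R=K^{2J},\quad\delta=R^{-1/2},\quad\alpha=\frac n{n+1},\quad\kappa=\frac1{(n+1)(n+2)},\quad A=\frac{n+1}\kappa.
\]
Constants implicit in $\lesssim$ and $O(\cdot)$ may now depend on $J$. Exponents written $C$ or $c$ depend only on $n$, and $X\lessapprox Y$ means $X\lesssim K^CY$. Estimates stated with $\lessapprox$ are trivial if $J$ is bounded in terms of $n$, so $J$ is always assumed large.

A finitely supported measure $m$ on $\Z^{n+1}$ is \emph{admissible at scale $R$} if $|t|\lesssim R$ on its support and $m(B(z,r))\le r^n$ for $r\ge1$. Its rescaling $\nu(F)=R^{-n}m(RF)$ satisfies $\nu(B(z,r))\le r^n$ for $r\ge\delta$.

For $0\le j\le J$, the \emph{caps of level $j$} are the cubes of side $\sigma=K^{-j}$ that partition $\UU$. For a cap $\tau$ with centre $\xi_\tau$, put
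\[
\Phi_\tau(x,t)=(\sigma(x+t\xi_\tau),\sigma^2t).
\]
Write $v(\xi)=(-\xi,1)$. The \emph{$(w,\ell)$-tube} with direction $\xi$ and centre $(x_0,t_0)$ is
\[
\{(x,t):|t-t_0|\le\ell,\ |x-x_0+(t-t_0)\xi|\le w\}.
\]
An $r$-cube is a dyadic cube of side $r$ in $\R^{n+1}$. A set $\Xi\subset\UU$ is \emph{$d$-narrow in $\tau$} if $\Xi\cap\tau$ lies within $O(\sigma/K)$ of a union of $(\log R)^{O(1)}$ affine subspaces of dimension $d$.

The following notions depend on an \emph{order} $k\in\{n,n+1\}$.
\begin{itemize}
\item A \emph{flat} is an affine subspace of $\R^n$ of dimension $k-2$.
\item A \emph{field} $\Theta$ assigns a set $\Theta(z)\subset\UU$ to each $z\in\R^{n+1}$. Put $\Theta(B)=\bigcup_{z\in B}\Theta(z)$. For a tube $T$ with direction $\xi$, put $T\setminus\Theta=\{z\in T:\xi\notin\Theta(z)\}$.
\item A field has \emph{depth} $\rho\in[\delta^{1/3},1]$ if, for each ball $B$ of radius $\delta$, the set $\Theta(B)$ is $(k-2)$-narrow in every cap of side at least $K\rho$. This holds, for example, if each $\Theta(B)$ lies within $O(\rho)$ of $O(\log R)$ flats.
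\item A field has \emph{cost} at most $\lambda$ if it is contained in a finite union of fields of depths $\rho_i$, with $\sum_i\rho_i^\kappa\le\lambda$.
\item A set $\mathcal N\subset\R^{n+1}\times\UU$ is \emph{$\lambda$-negligible} if there is a field $\Theta$ of cost $\lessapprox\lambda$ such that every $(\delta,1)$-tube $T$, with direction $\xi$, satisfies
\[
\nu\{z\in T\setminus\Theta:(z,\xi)\in\mathcal N\}\lessapprox\lambda\,\delta^{n-n/k}.
\]
\end{itemize}
A union of $O(1)$ sets that are $\lambda$-negligible is again $\lambda$-negligible. Three elementary devices are used repeatedly.

\emph{Greedy covering.} Suppose that every non-empty subset of a set with $R^{O(1)}$ elements has a proportion at least $\lambda$ in some member of a given family. Then $O(\lambda^{-1}\log R)$ members cover the set.

\emph{Numbering.} Suppose that for each $r$-cube $B$, where $r\ge\delta$, the set $\Theta(B)$ lies within $O(\rho)$ of $M$ flats. Numbering the flats in each cube shows that $\Theta$ has cost at most $M\rho^\kappa$.

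\emph{Stacking.} Let $\sigma_1$ be a power of $K^{-1}$ with $\sigma_1^A\ge\delta^{1/3}$. Suppose that each cap $\tau$ with side in $(\sigma_1^A,\sigma_1]$ carries a field $\Theta_\tau$ such that $\Theta_\tau(B)$ is $(k-2)$-narrow in $\tau$ for every $\delta$-ball $B$. Let $\Theta(z)$ consist of those $\xi$ that belong to $\Theta_\tau(z)$ for all such caps $\tau\ni\xi$. The restriction of $\Theta$ to a cap of side $\sigma_1$ has depth $\sigma_1^A$. Hence $\Theta$ has cost at most $\sigma_1^{A\kappa-n}=\sigma_1$. Moreover, $T\setminus\Theta$ is the union of the $O(1)$ sets $T\setminus\Theta_\tau$ for which $\tau$ contains the direction of $T$.

\begin{lemma}\label{kak}
Let $\tau$ be a cap of side $\sigma$, let $\delta\le\rho\le1$, and let $w$ and $\ell\le1$ be dyadic numbers with $\delta\le w\le\sigma\ell$. Suppose that a measure $\mu$ gives mass at most $M_1$ to each $(w,w/\sigma)$-tube, and at most $M_2$ to each $(\sigma\ell,\ell)$-tube, with direction $\xi_\tau$. Then there is a field $\Theta$ such that $\Theta(B)$ lies within $O(\rho\sigma)$ of $O(\log R)$ flats for each $w$-ball $B$, and
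\[
\mu(T\setminus\Theta)\lesssim\rho^{-1}M_1^{1-1/k}M_2^{1/k}
\]
for each $(w,\ell)$-tube $T$ with direction in $\tau$. If $\tau=\UU$, then $\Theta$ is constant on $w$-cubes.
\end{lemma}

\begin{proof}
Apply $\Phi_\tau$ and a dilation. Then $\tau$ becomes $\UU$, and the two kinds of tube in the hypothesis become comparable to unit cubes $q$ and to large cubes of side $\sigma\ell/w$. Tile space by large cubes. Each $T$ meets $O(1)$ of them, so they may be treated separately. In one large cube, take a family $\mathbb T$ of $R^{O(1)}$ tubes of width $O(1)$ such that the part of any $T$ in the cube lies in a member whose direction is within $\rho$ of that of $T$.

The multilinear Kakeya theorem of Guth \cite{Gu}, in the form \cite[Theorem 1]{CV}, states that
\[
\sum_q\Big(\sum_{T_1,\dots,T_k\in\mathbb T\text{ meeting }q}|v_1\wedge\dots\wedge v_k|\Big)^{1/(k-1)}\lesssim(\#\mathbb T)^{k/(k-1)},
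\]
where $v_i$ is a unit vector along $T_i$. Assign to each $q$ a flat that minimises the number $N(q)$ of tubes that meet $q$ and have direction at distance at least $\rho$ from the flat. Choosing tubes successively gives at least $N(q)^k$ tuples in which each direction is at distance at least $\rho$ from the affine span of its predecessors. Their wedge products are $\gtrsim\rho^{k-1}$. Therefore $\|N\|_{\ell^{k/(k-1)}}\lesssim\rho^{-1}\#\mathbb T$, and H\"older's inequality gives
\[
\sum_q\mu(q)N(q)\lesssim\rho^{-1}M_1^{1-1/k}M_2^{1/k}\,\#\mathbb T.
\]
Thus, for at least half of the tubes, the cubes that meet the tube and whose flat is at distance at least $\rho$ from its direction have total mass $O(\rho^{-1}M_1^{1-1/k}M_2^{1/k})$. Remove these tubes and repeat. After $O(\log R)$ rounds no tube is left. On each $q$, let $\Theta$ be the $2\rho$-neighbourhood of the flats assigned to $q$, and undo the scaling.
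\end{proof}

\subsection{The case of order $n+1$}\label{transsec}
For $k=n+1$, Lemma \ref{kak} bounds $\nu(T\setminus\Theta)$ by about $\delta^{n-n/k}=\delta^{n\alpha}$. This is improved by the following special case of \cite[Theorem 1]{He}, in which $|X|_\sigma$ denotes the covering number at scale $\sigma$.

\begin{thmB}[He]
There is $\epsilon_0>0$, depending only on $n$, such that the following holds for small $\sigma$. Let $X$ lie in the unit ball of $\R^{n+1}$, and let $\mathbb P$ be a probability measure on unit vectors. Suppose that $|X|_\sigma\ge\sigma^{\epsilon_0-n}$, and that for all $\rho\ge\sigma$, all $z$ and all unit vectors $e$,
\[
|X\cap B(z,\rho)|_\sigma\le\sigma^{-\epsilon_0}\rho^\kappa|X|_\sigma,\qquad\mathbb P\{v:|v\cdot e|\le\rho\}\le\sigma^{-\epsilon_0}\rho^\kappa.
\]
Then there is $v$ in the support of $\mathbb P$ such that $|\pi_{v^\perp}X'|_\sigma\ge\sigma^{-n\alpha-\epsilon_0}$ for every $X'\subset X$ with $|X'|_\sigma\ge\sigma^{\epsilon_0}|X|_\sigma$.
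\end{thmB}

\begin{lemma}\label{trans}
There is $c'>0$, depending only on $n$, such that for every admissible $m$ the whole of $\R^{n+1}\times\UU$ is $\delta^{c'}$-negligible of order $n+1$.
\end{lemma}

\begin{proof}
Put $c=\epsilon_0/4$, $\sigma_1=K^{-\lfloor J/(3A)\rfloor}$ and $\Lambda=\sigma_1^{-c/(4(n+1))}$. It is enough to prove $\Lambda^{-\kappa/2}$-negligibility.

First restrict $\nu$ to the $\delta$-cubes of mass less than $\delta^n/\Lambda$. Lemma \ref{kak}, with $\tau=\UU$, $w=\delta$, $\ell=1$ and $\rho=\Lambda^{-1/2}$, bounds the mass of $T\setminus\Theta$ by $O(\Lambda^{1/2-\alpha}\delta^{n\alpha})$. This is sufficient, so from now on every occupied $\delta$-cube is assumed to have mass at least $\delta^n/\Lambda$.

Fix a side $\sigma\in(\sigma_1^A,\sigma_1]$ and put $r=\delta/\sigma\le\sigma$. Call an $r$-cube $B$ \emph{full} if $\nu(B)\ge\sigma^cr^n$. For a cap $\tau$ of side $\sigma$, call a point $z$ of a full cube $B$ \emph{$\tau$-rich} if the $(2\delta,r)$-tube with centre $z$ and direction $\xi_\tau$ has $\nu|_B$-mass at least $\sigma^{c-\alpha}\delta^n$. Call $\tau$ \emph{exceptional} for a full cube $B$ if the $\tau$-rich points of $B$ have mass at least $\sigma^c\nu(B)$.

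Rescale a full cube to unit size, and let $X$ be the image of the support of $\nu|_B$. Then
\[
|X|_\sigma\gtrsim\sigma^{c-n},\qquad|X\cap B(z,\rho)|_\sigma\lesssim\Lambda(\rho/\sigma)^n,
\]
so $X$ satisfies the hypotheses of Theorem B. If $\tau$ is exceptional, its rich points give a subset $X'$ with $|X'|_\sigma\gtrsim\sigma^c\Lambda^{-1}|X|_\sigma$. The projection of $X'$ along $v(\xi_\tau)$ has covering number $O(\sigma^{\alpha-c-n})=O(\sigma^{-n\alpha-c})$. The conclusion of Theorem B therefore fails for every exceptional direction.

It follows that any non-empty set of exceptional caps has a proportion greater than $\sigma^{-\epsilon_0}\rho^\kappa$ within $O(\rho)$ of one flat, for some $\rho\in[\sigma,1]$. Remove these caps and repeat. The successive proportions have sum $O(\log R)$, so the successive widths satisfy $\sum_i\rho_i^\kappa\lesssim\sigma^{\epsilon_0}\log R$. Numbering separately for each dyadic width shows that the field of exceptional caps has cost $\lessapprox\sigma^{\epsilon_0}$.

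Next apply Lemma \ref{kak} three times, with $\tau=\UU$ and $\rho=1/\Lambda$. This gives fields $\Theta_1,\Theta_2,\Theta_3$, the first constant on $\sigma$-cubes, such that
\begin{align*}
\nu(T\setminus\Theta_1)&\lesssim\Lambda\sigma^{n\alpha}&&\text{for $(\sigma,1)$-tubes},\\
\nu(T\setminus\Theta_2)&\lesssim\Lambda\sigma^{-\alpha}\delta^n&&\text{for $(\delta,r)$-tubes},\\
\nu_0(T\setminus\Theta_3)&\lesssim\Lambda\sigma^{c/(n+1)}\sigma^{-\alpha}\delta^n&&\text{for $(\delta,r)$-tubes}.
\end{align*}
Here $\nu_0$ is the restriction of $\nu$ to the $r$-cubes that are not full.

For $\tau$ of side $\sigma$, let $W_\tau$ consist of those $z$ such that $\xi_\tau$ lies in none of the sets $\Theta_i(z)$ and $\tau$ is not exceptional for the $r$-cube containing $z$. Since $\sigma\le1/\Lambda$, the pairs $(z,\xi)$ with $\xi\in\tau$ and $z\notin W_\tau$ form a field of cost $\lessapprox\Lambda^{-\kappa}$.

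Split $\nu|_{W_\tau}=\mu'+\mu''$, where $\mu''$ is the part carried by the $\tau$-rich points. These measures satisfy the hypotheses of Lemma \ref{kak} for the cap $\tau$, with $w=\delta$, $\ell=1$ and
\begin{align*}
M_1&\lesssim\Lambda\sigma^{c/(n+1)}\sigma^{-\alpha}\delta^n,&M_2&\lesssim\Lambda\sigma^{n\alpha}&&\text{for }\mu',\\
M_1&\lesssim\Lambda\sigma^{-\alpha}\delta^n,&M_2&\lesssim\Lambda\sigma^c\sigma^{n\alpha}&&\text{for }\mu''.
\end{align*}
The first bound uses the definition of richness in the full cubes and $\Theta_3$ in the others. The last uses $\mu''(B)\le\sigma^c\nu(B)$ and the fact that $\Theta_1$ is constant on each $r$-cube $B$. Since $n(1-\alpha)=\alpha$, in both cases
\[
M_1^\alpha M_2^{1-\alpha}\lesssim\Lambda\sigma^{c/(2(n+1))}\delta^{n\alpha}\le\Lambda^{-1}\delta^{n\alpha}.
\]
Apply Lemma \ref{kak} to both measures with $\rho=1/K$, and let $\Theta_\tau$ be the union of the two fields. Stacking the fields $\Theta_\tau$ completes the proof.
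\end{proof}

\subsection{The case of order $n$}\label{flatsec}
Here the bound $\nu(T)\lesssim\delta^{n-1}$ is trivial, and it is attained when $\nu$ lives on a hyperplane. The next lemma shows that hyperplanes are the only obstruction.

\begin{lemma}\label{flat}
There are $c_1,C>0$, depending only on $n$, with the following property. Let $m$ be admissible and supported in a ball of radius $O(R)$, and let $\beta=\delta^\eta$ with $0<\eta\le c_1$ fixed. Then there are $O(\beta^{-C})$ strips of half-width $\delta^{c_1}$, with complement $\Omega$ in $\UU$, such that $\R^{n+1}\times\Omega$ is $\beta^\kappa$-negligible of order $n$.
\end{lemma}

\begin{proof}
Put $J_1=3A$, $J_2=3A^2$, $r_0=K^{-\lfloor J/(4J_2)\rfloor}$ and $\sigma_1=r_0^3$. Take $c_1$ so small that $\delta^{c_1}$, and every fixed power of $\beta$ that occurs below, exceeds $r_0^{1/2}$. The scales used are
\[
r=r_0^j,\qquad w=\sigma_1r\ge\delta,\qquad J_1\le j<J_2.
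\]

Two facts are needed. First, the part of a $(\delta,1)$-tube over a time interval of length $\ell\ge\delta$ has mass $O(\ell\delta^{n-1})$. Second, Lemma \ref{kak} with $\tau=\UU$ and $\rho=h$, applied to $(\delta,\ell)$-tubes and summed along $T$, gives the following for $h\ge\delta^{1/3}$.
\begin{enumerate}
\item[$(*)$] If $\nu(Y\cap B)\le h^{2n}\ell^n$ for all $\ell$-cubes $B$, where $\delta\le\ell\le1$, then there is a field $\Theta$ of depth $h$ such that $\nu(Y\cap(T\setminus\Theta))\lesssim h\delta^{n-1}$ for all $(\delta,1)$-tubes $T$.
\end{enumerate}

\emph{Step 1: local plates.} Fix $r$. A \emph{plate} is the intersection of an $r$-cube with the $10nw$-neighbourhood of a hyperplane. Let $M=\beta^{-C_2}$, with $C_2$ large. In each $r$-cube, choose plates one at a time, for as long as some plate contains mass at least $r^n/M$ not yet covered. This chooses $O(M)$ plates in each cube. Let $Y$ be the uncovered set. The claim is that $Y\times\UU$ is $\beta^\kappa$-negligible.

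By $(*)$, discard the $r$-cubes $B$ with $\nu(B)<\beta^{2n}r^n$ and the $w$-cubes $q$ with $\nu(Y\cap q)<\beta^{2n}w^n$. For a remaining cube $B$, let $X_B$ be its set of remaining $w$-cubes. Then $\#X_B\lesssim\beta^{-2n}\sigma_1^{-n}$, and
\begin{equation}\label{noplate}
\text{no plate contains more than $M^{-1}\beta^{-2n}\sigma_1^{-n}$ members of $X_B$.}
\end{equation}
For a cap $\tau$ of side $\sigma_1$, let $X_{B,\tau}$ consist of those $q\in X_B$ for which the $(10nw,r)$-tube with direction $\xi_\tau$, centred at the centre of $q$, meets at least $\beta/\sigma_1$ members of $X_B$. A $(\delta,1)$-tube with direction in $\tau$ meets at most $\beta/\sigma_1$ members of each $X_B\setminus X_{B,\tau}$. These cubes contribute $O(\beta\delta^{n-1})$ in total to its mass.

Call $\tau$ \emph{dense} for $B$ if $\#X_{B,\tau}\ge\beta^{3n}\sigma_1^{-n}$. Let $Y_\tau$ be the union of the members of $X_{B,\tau}$ over all $B$ for which $\tau$ is not dense. Then $\nu(Y_\tau\cap B)\lesssim\beta^n\nu(B)$ for each $B$. Consider a subcap of $\tau$ of side $\sigma\in(\sigma_1^A,\sigma_1]$. Since $\sigma\ge r$, Lemma \ref{kak} applies to $\nu|_{Y_\tau}$ and $(\delta,1)$-tubes, with
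\[
M_1\lesssim\delta^n/\sigma,\qquad M_2\lesssim\beta^n\sigma^{n-1},\qquad\rho=1/K.
\]
It gives the bound $O(K\beta\delta^{n-1})$. By stacking, $\bigcup_\tau Y_\tau\times\tau$ is $\beta$-negligible.

It remains to show that the dense caps form a field of cost $\lessapprox\beta$. Put $\lambda=\beta^{5n^2+1}$ and $\rho=(\lambda\beta)^{1/\kappa}$. By greedy covering and numbering, it suffices to show that each non-empty set $\mathcal T$ of caps that are dense for $B$ has a proportion $\lambda$ of its centres within $\rho$ of one flat.

Suppose not. Then in all but a proportion $n\lambda$ of the tuples $(\tau_1,\dots,\tau_n)\in\mathcal T^n$, each centre is at distance at least $\rho$ from the affine span of its predecessors. By H\"older's inequality, the average of $\#\bigcap_iX_{B,\tau_i}$ over all tuples is $\gtrsim\beta^{5n^2}\#X_B$. Hence there is a tuple for which the vectors $v_i=v(\xi_{\tau_i})$ and the set $X'=\bigcap_iX_{B,\tau_i}$ satisfy
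\[
|v_1\wedge\dots\wedge v_n|\gtrsim\rho^{n-1},\qquad\#X'\gtrsim\beta^{5n^2+3n}\sigma_1^{-n}.
\]
For each $i$, the set $X'$ is covered by $O(\beta^{-2n-1}\sigma_1^{1-n})$ tubes of width $O(w)$ parallel to $v_i$. Divide $X'$ into slices $X'_s$ of thickness $w$ parallel to the span of the $v_i$, and let $N_{i,s}$ be the number of tubes of the $i$th family that meet $X'_s$. Each tube meets $O(1)$ slices. The Loomis--Whitney inequality in the basis $v_1,\dots,v_n$ gives $(\#X'_s)^{n-1}\lesssim\rho^{-C}\prod_iN_{i,s}$. Summing over $s$ with H\"older's inequality,
\[
\#X'\lesssim\rho^{-C}\big(\max_s\#X'_s\big)^{1/n}\beta^{-2n-1}\sigma_1^{1-n}.
\]
So some slice has $\gtrsim\beta^C\sigma_1^{-n}$ members, with $C$ independent of $C_2$. This contradicts \eqref{noplate} if $C_2$ is large, and the claim follows. From now on, only the chosen plates are called plates.

\emph{Step 2: tubes along which the plates turn.} Let $T$ be a $(\delta,1)$-tube with direction $\xi$. It meets $O(M/r)$ plates at scale $r$. Call one of these \emph{tangent} to $T$ if its unit normal $e$ satisfies $|e\cdot v(\xi)|\le\sigma_1M/\beta$. Any other plate meets $T$ over a time interval of length $O(r\beta/M)$. Together, the other plates contribute $O(\beta\delta^{n-1})$ to the mass of $T$.

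Partition the unit vectors, modulo sign, into \emph{classes} of diameter at most $r_0$, so that each ball of radius $r_0$ meets $O(1)$ classes. A plate belongs to the class of its normal. A class is \emph{popular} for $T$ if it contains at least $\beta^2/r$ plates tangent to $T$. There are $O(M/\beta^2)$ popular classes. Call $T$ \emph{twisted} at scale $r$ if at least $\beta/r$ tangent plates belong to unpopular classes. If $T$ is not twisted, those plates contribute $O(\beta\delta^{n-1})$ to its mass.

On a $\delta$-cube $q$, with centre $z_q$, let $\Theta_r$ be the set of directions of the twisted tubes that meet $q$. Fix a cap $\tau$ of side $r$. The tubes that meet $q$ and have direction in $\tau$ meet $O(M/r)$ plates altogether. Denote this set of plates by $\mathcal P$.

Let $T$ be a twisted tube of this kind. Among its tangent plates in unpopular classes, $O(\beta^2/r)$ lie within time $\beta^2/M$ of $q$, and $O(\beta^2/r)$ have normal within $r_0$ of any given vector. Hence a proportion $\gtrsim(\beta/M)^2$ of the pairs in $\mathcal P^2$ consist of plates that are tangent to $T$, lie at time distance at least $\beta^2/M$ from $q$, and have normals at least $r_0$ apart modulo sign.

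Take a plate in such a pair. Let $\{e\cdot z=y\}$ be its hyperplane, and let $s$ be the time of the centre of its $r$-cube minus the time of $z_q$. Since the plate meets $T$ and is tangent to it,
\[
|e\cdot z_q-y+s\,e\cdot v(\xi)|\lesssim r\sigma_1M/\beta.
\]
By tangency, the spatial part $e_x$ of $e$ has length $\sim1$. So $\xi$ lies within $O(r\sigma_1M^2\beta^{-3})$ of a hyperplane with normal $e_x$ that depends only on $q$ and the plate. Both normals in the pair are orthogonal to $v(\xi)$ up to an error $r_0^2$, so their spatial parts make an angle $\gtrsim r_0$. Thus the pair confines $\xi$ to the $rr_0$-neighbourhood of a flat that depends only on $q$ and the pair.

Averaging over pairs, and applying greedy covering to a maximal $\delta$-separated subset, shows that $\Theta_r(q)\cap\tau$ lies within $O(rr_0)$ of $O((M/\beta)^2\log R)$ flats. Number these flats for each $r$, $q$ and $\tau$. Fixing a cap of side $r_0^{J_1}$ and one number for each $r$ gives a field of depth $r_0^{J_2}$. The field $\Theta=\bigcap_r\Theta_r$ therefore has cost
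\[
\lessapprox r_0^{-nJ_1}(M/\beta)^{2J_2}r_0^{\kappa J_2}=r_0^{J_1}(M/\beta)^{2J_2}\le\beta.
\]
If $T\setminus\Theta$ is non-empty, then $T$ is not twisted at some scale $r$. For that scale, only the tangent plates in popular classes remain to be considered.

\emph{Step 3: popular classes.} Define $h$ by $h^\kappa=\beta^3/M$. Call a class \emph{large} at scale $r$ if the union of its plates has mass at least $h^{2n}$, and \emph{small} otherwise. Each point lies in $O(M)$ plates, so there are $O(Mh^{-2n})$ large classes. If a plate of a large class is tangent to $T$, the direction of $T$ lies in a strip of half-width $O(r_0)$ determined by the class. These strips, for all $r$, are the ones in the statement. So if the direction of $T$ lies in $\Omega$, all its popular classes are small.

Apply $(*)$, with $\ell=1$, to the union of the plates in each small class. At each point $z$, take the union of the resulting fields over the small classes of the $O(M)$ plates in the $r$-cube containing $z$. This field has cost $O(Mh^\kappa)=O(\beta)$. Outside it, the popular classes contribute $O(M\beta^{-2}h\delta^{n-1})=O(\beta\delta^{n-1})$ to the mass of $T$. This completes the proof.
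\end{proof}

\subsection{From negligible sets to estimates}\label{ansec}
Each cap $\tau$ is given a partition of $\R^{n+1}$ into \emph{cells} $Q$, with centres $z_Q\in\Phi_\tau^{-1}(K^2\Z^{n+1})$. The cells of $\UU$ are the cubes of side $K^2$ with these centres. For a child $\theta$ of $\tau$, tile space by the preimages of those cubes under $\Phi_\theta$. The cell of $\theta$ belonging to a tile is the union of the cells of $\tau$ whose centres lie in the tile. Since $|\Phi_\theta z|_\infty\le2K^{-1}|\Phi_\tau z|_\infty$, induction gives $|\Phi_\tau(z-z_Q)|_\infty\le K^2$ on each cell $Q$ of $\tau$.

Fix $\psi\sim(1+|z|)^{-10n}$ with Fourier support in the unit ball, and put
\[
\psi_Q(z)=\psi\big(K^{-2}\Phi_\tau(z-z_Q)\big).
\]

A \emph{selection of length $l\le J$} assigns to each cap $\theta$ of level $1,\dots,l$ a set $G_\theta$ that is a union of cells of the parent of $\theta$. For $\theta\subset\tau$, let $G^\theta_\tau$ be the intersection of the sets $G_{\theta'}$ with $\theta\subset\theta'\subsetneq\tau$, and put $G^\theta=G^\theta_\UU$. With $f_\theta=f1_\theta$, the \emph{sum} of the selection is
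\[
U=\sum_{\theta\text{ of level }l}1_{G^\theta}Ef_\theta.
\]
The selection is \emph{$d$-narrow at level $j$} if, for each $\tau$ of level $j$ and each $z$, the union of the caps $\theta\subset\tau$ of level $l$ with $z\in G^\theta_\tau$ is $d$-narrow in $\tau$. Every selection is $n$-narrow at every level. The following lemma is proved in the appendix.

\begin{lemma}\label{dec}
Let $m$ be admissible, $k\in\{n,n+1\}$ and $0\le j_0\le l_0\le l$. Suppose that a selection of length $l$ is $(k-2)$-narrow at the levels $j<j_0$ and $(k-1)$-narrow at the levels $j<l_0$. Then, with $\sigma=K^{-l}$,
\[
\sum_zm(z)^{2/k}|U(z)|^2\lessapprox K^{n(l-l_0)-2\kappa j_0}\sum_{\theta,Q}\big(\sigma^{n+2}m(Q\cap G^\theta)\big)^{2/(k+1)}\|\psi_QEf_\theta\|_2^2,
\]
where $\theta$ ranges over the caps of level $l$ and $Q$ over the cells of $\theta$.
\end{lemma}

\begin{lemma}\label{neg}
Let $m$ be admissible, $\Omega\subset\UU$ and $\lambda\le1$. Suppose that $\R^{n+1}\times\Omega$ is $\lambda$-negligible of order $k$, and that $\nu(T)\lessapprox\delta^{n-n/k}$ for all $(\delta,1)$-tubes with direction in $\Omega$. Let $f$ be supported in $\Omega$. If a selection of length $J$ is $(k-1)$-narrow at the levels $j<l_0$, where $J/2\le l_0\le J$, then
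\[
\sum_zm(z)^{2/k}|U(z)|^2\lessapprox K^{n(J-l_0)}\lambda^{2/(k+1)}R^\alpha\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $\Theta_1,\Theta_2,\dots$ be the fields, of depths $\rho_i$, given by negligibility. For each cap $\theta$ of level $\lceil J/3\rceil$, label each cell $Q$ of its parent by the least $i$ such that $\Theta_i(Q/R)$ meets $\theta$, or by $0$ if there is none. Intersecting each such $G_\theta$ with the cells labelled $i$ gives a new selection, with sum $U_i$, and $U=\sum_{i\ge0}U_i$. The labelled cells have diameter less than $R^{1/2}$. So for $i\ge1$, the new selection is $(k-2)$-narrow at each level $j$ with $K^{-j}\ge K\rho_i$.

Apply Lemma \ref{dec} to each $U_i$. If a cap $\theta$ of level $J$ contains some $\xi\in\Omega$, and $Q$ is one of its cells, then $Q/R$ is covered by $O(K^C)$ of the $(\delta,1)$-tubes with direction $\xi$. Hence $m(Q)\lessapprox R^n\delta^{n-n/k}$. For $i=0$, the mass $m(Q\cap G^\theta)$ satisfies this bound with an extra factor $\lambda$. By Plancherel's theorem in $x$, the sum of $\|\psi_QEf_\theta\|_2^2$ over the cells of positive mass is $\lessapprox R\|f_\theta\|_2^2$. For both values of $k$,
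\[
R\,\big(\delta^{n+2}R^n\delta^{n-n/k}\big)^{2/(k+1)}=R^\alpha.
\]
So the weighted norm of $U_i$ is $\lessapprox K^{n(J-l_0)/2}R^{\alpha/2}\|f\|_2$ times $\rho_i^\kappa$ if $i\ge1$, and times $\lambda^{1/(k+1)}$ if $i=0$. The triangle inequality completes the proof.
\end{proof}

\begin{lemma}\label{broad}
There is $c_2>0$, depending only on $n$, with the following property. For every admissible $m$ there are sets $\Xi(z)$ of caps of level one, each with union $(n-1)$-narrow in $\UU$, such that for each cap $\theta$ of level one and each $f$ supported in $\theta$,
\[
\sum_{z:\ \theta\notin\Xi(z)}m(z)^{2/(n+1)}|Ef(z)|^2\lessapprox R^{\alpha-c_2}\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{kak} to $\nu$, with $k=n+1$, $\tau=\UU$, $w=\delta$, $\ell=1$ and $\rho=1/K$. Let $\Xi(z)$ consist of the caps that meet $\Theta(z/R)$. Restrict $m$ to $\{z:\theta\notin\Xi(z)\}$. After this restriction, each $(\delta,1)$-tube with direction in $\theta$ has $\nu$-mass $O(K\delta^{n\alpha})$. By Lemma \ref{trans}, Lemma \ref{neg} now applies, with $k=n+1$, $\Omega=\theta$, $l_0=J$ and the selection in which every set is $\R^{n+1}$.
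\end{proof}

\subsection{Conclusion of the proof}
Move the mass of each unit lattice cube to one of its corners $z$. On that cube,
\[
|Ef|^2\lesssim\int|Ef(z+y)|^2(1+|y|)^{-2n}\,dy,
\]
and translating $Ef$ only multiplies $f$ by a unimodular function. So it suffices to prove Lemma \ref{key} for admissible $m$. For any fixed $J$, one may also assume that $R=K^{2J}$ with $K$ large.

Apply Lemma \ref{flat}, with $\eta$ so small that it gives at most $R^{\epsilon/2}$ strips. Their half-width is $R^{-c_1/2}$, so $c_0=c_1/4$ will serve. Put $\lambda=\beta^\kappa$, and let $f$ be supported in $\Omega$. Define $l_0$ by
\[
K^{J-l_0}\le\lambda^{-1/(n(n+1))}<K^{J-l_0+1}.
\]

Let $\tau$ be a cap of level less than $l_0$, with side $\sigma$. For $r\ge1$, each $(r/\sigma,r/\sigma^2)$-tube has $m$-mass $O(r^n\sigma^{-n-1})$. So for a suitable $\Gamma\lessapprox\sigma^{-n-1}$, placing the mass $m(Q)/\Gamma$ at $\Phi_\tau z_Q$ for each cell $Q$ of $\tau$ gives a measure that is admissible at scale $R'=\sigma^2R$. Apply Lemma \ref{broad} to this measure, with the same $K$. For a child $\theta$ of $\tau$, let $G_\theta$ be the union of the cells $Q$ for which the rescaled cap $\theta$ belongs to $\Xi(\Phi_\tau z_Q)$. For caps of level greater than $l_0$, put $G_\theta=\R^{n+1}$.

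This selection, of length $J$, is $(n-1)$-narrow at the levels $j<l_0$. If $U$ is its sum, then
\[
Ef=U+\sum_{l=1}^{l_0}V_l,
\]
where $V_l$ is the sum of the selection of length $l$ that uses the sets $G_\theta$ at the levels below $l$ and their complements at level $l$. Since $m(z)\le m(z)^{2/n}$, Lemma \ref{neg} with $k=n$ gives
\[
\|U\|_{L^2(m)}^2\lessapprox\lambda^{1/(n+1)}R^\alpha\|f\|_2^2.
\]

For $V_l$, use Lemma \ref{dec} with $k=n$, $j_0=0$, and $l-1$ in place of $l_0$. Let $\theta$ have level $l$, and let its parent $\tau$ have side $\sigma$. Then $|Ef_\theta|=\sigma^{n/2}|Eg\circ\Phi_\tau|$, where $g$ is supported in the rescaled cap and $\|g\|_2=\|f_\theta\|_2$. If a cell $Q$ of $\tau$ lies in the cell $Q'$ of $\theta$, then
\[
\|\psi_{Q'}Ef_\theta\|_2^2\lessapprox\sigma^{-2}\int|Eg(\Phi_\tau z_Q+y)|^2(1+|y|)^{-2n}\,dy.
\]
Also, $m(Q'\setminus G_\theta)^{2/(n+1)}$ is at most the sum of $m(Q)^{2/(n+1)}$ over the cells $Q\subset Q'\setminus G_\theta$. Lemma \ref{broad}, applied for each $y$, therefore yields
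\[
\|V_l\|_{L^2(m)}^2\lessapprox\sigma^{-2}(\sigma^{n+2}\Gamma)^{2/(n+1)}(R')^{\alpha-c_2}\|f\|_2^2\lessapprox(R')^{-c_2}R^\alpha\|f\|_2^2.
\]
Here $R'=K^{2(J-l+1)}\ge\lambda^{-2/(n(n+1))}$.

Altogether, $\|Ef\|_{L^2(m)}^2\lesssim K^C\lambda^cR^{2s_n}\|f\|_2^2$. Now $\lambda=R^{-\eta\kappa/2}$ and $K=R^{1/(2J)}$, so choosing $J$ large in terms of $\eta$ proves Lemma \ref{key}. \qed

\section{Proof of Failure of Boundedness Below the Critical Index}\label{negsec}
The necessary conditions are consequences of Bourgain's example \cite{Bo}. For each $\epsilon>0$ and arbitrarily large $N$, it provides $f$ with $\widehat f$ supported where $|\xi|\sim N$ and
\begin{equation}\label{bourgain}
\Big\|\sup_{0<t<1/N}|S^tf|\Big\|_2\gtrsim N^{s_n-\epsilon}\|f\|_2.
\end{equation}
Suppose that $P^*_\gamma$ is bounded from $H^s$ into $L^2$. Let $\widehat f$ be supported where $|\xi|\sim L$, and put $h=L^{-2/\gamma}$. The expansion
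\[
S^tf=\sum_{j\ge0}\frac{t^{\gamma j}}{j!}P^t_\gamma\big((-\Delta)^jf\big)
\]
gives $\|\sup_{0<t<h}|S^tf|\|_2\lesssim L^s\|f\|_2$. A dilation turns the frequency $L$ and the time $h$ into $N=hL^2$ and $1/N$. Comparison with \eqref{bourgain} shows that $s\ge2s_n(1-1/\gamma)$. For $S^*$, the same argument with $h=1$ gives $s\ge2s_n$. This completes the proofs of Theorems \ref{main} and \ref{complex}. \qed

\section{Further Remarks}\label{remsec}
Estimate \eqref{aim} is stronger than Theorem \ref{main}, since it uses no cancellation between frequencies:
\[
\Big\|\sup_{0<t<1}\sum_k|S^tf_k|\Big\|_{L^2(\R^n)}\lesssim\|f\|_{H^{n/(n+1)}(\R^n)}.
\]
By Gaussian averaging, Theorem \ref{main} also bounds $\sup_{0<t<1}|S^{t+ig(t)}f|$ on $H^{n/(n+1)}$, uniformly over all functions $g\ge0$.

The usual density argument and Theorem \ref{complex} show that $P^t_\gamma f\to(2\pi)^nf$ almost everywhere as $t\to0$, for every $f\in H^{2s_n(1-1/\gamma)}(\R^n)$. For $1<\gamma<2$ this index is smaller than $s_n$.

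The restriction $n\ge3$ enters only through Theorem A. Lemma \ref{key} is proved for all $n\ge2$, so Theorems \ref{main}--\ref{inverse} hold in the plane as soon as the estimate of Theorem A is available there. No claim is made here about the symbols $|\xi|^a$ with $a\ne2$ that were considered in \cite{Ba}.

\section*{Appendix: Proof of Lemma \ref{dec}}
For $0\le d\le n$, put $p=(d+2)/2$ and $q=2(d+2)/d$, so that $1/p+2/q=1$. The decoupling theorem of Bourgain and Demeter \cite{BD} is used in the following form. Suppose that each $F_\theta$ has Fourier support within $O(K^{-2})$ of the part of the paraboloid above a cap $\theta$ of level one, and that these caps lie within $O(1/K)$ of an affine subspace of dimension $d$. Then, for every $\epsilon>0$,
\begin{equation}\label{bd}\tag{A.1}
\Big\|\sum_\theta F_\theta\Big\|_q^2\lesssim_\epsilon K^\epsilon\sum_\theta\|F_\theta\|_q^2.
\end{equation}
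Indeed, after a Galilean transformation and a rotation, the subspace is $\R^d\times\{0\}$, and the other frequency variables change $|\xi|^2$ by $O(K^{-2})$. One then applies \cite{BD} in $\R^{d+1}$ with the other spatial variables fixed, and uses Minkowski's inequality. For $d=0$ and $q=\infty$, there are only $O(1)$ terms. By the triangle inequality, \eqref{bd} extends to any $d$-narrow collection of caps.

Let $\tau$ have level $j\le l$, and let $Q$ be one of its cells. Each $G^\theta_\tau$ is a union of cells of $\tau$. Let $F_{\tau,Q}$ be the sum of $Ef_\theta$ over the caps $\theta\subset\tau$ of level $l$ with $Q\subset G^\theta_\tau$. Define
\[
\mathcal E_j(d)=\sum_{\tau\text{ of level }j}\ \sum_Qm(Q\cap G^\tau)^{1/p}\|\psi_QF_{\tau,Q}\|_q^2.
\]
For $j<l$ one has $F_{\tau,Q}=\sum F_{\theta,Q'}$. The sum is over the children $\theta$ of $\tau$ with $Q\subset G_\theta$, and $Q'$ is the cell of $\theta$ that contains $Q$. If the selection is $d$-narrow at level $j$, then \eqref{bd}, rescaled by $\Phi_\tau$, gives
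\[
\|\psi_QF_{\tau,Q}\|_q^2\lesssim K^{1/J}\sum_{\theta:\ Q\subset G_\theta}\|\psi_QF_{\theta,Q'}\|_q^2.
\]
Without narrowness, the same bound holds with $K^n$ in place of $K^{1/J}$.

Next, $(\sum_{Q\subset Q'}\psi_Q^q)^{1/q}\lesssim\psi_{Q'}$. Indeed, the left side is always $O(1)$. When $u=K^{-2}|\Phi_\theta(z-z_{Q'})|$ is large, each of the $O(K^{n+2})$ values $\psi_Q(z)$ is $O((Ku)^{-10n})$. H\"older's inequality now gives
\[
\sum_{Q\subset Q'\cap G_\theta}m(Q\cap G^\tau)^{1/p}\|\psi_QF_{\theta,Q'}\|_q^2\lesssim m(Q'\cap G^\theta)^{1/p}\|\psi_{Q'}F_{\theta,Q'}\|_q^2.
\]
Hence $\mathcal E_j(d)\lesssim K^{1/J}\mathcal E_{j+1}(d)$ at each $d$-narrow level, and $\mathcal E_j(d)\lesssim K^n\mathcal E_{j+1}(d)$ at every level.

If $\tau$ has side $\sigma$, the Fourier support of $\psi_QF_{\tau,Q}$ lies in a parallelepiped of volume $O(\sigma^{n+2})$. Bernstein's inequality is now used three times.

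At level $0$, it bounds the left side of the lemma by $\lessapprox\mathcal E_0(k-2)$. Iterate up to level $j_0$ with $d=k-2$.

At level $j_0$, one has $\sigma^{n+2}m(Q)\lessapprox\sigma=K^{-j_0}$. Changing $d$ from $k-2$ to $k-1$ decreases $1/p$ by $2/(k(k+1))\ge2\kappa$. Bernstein's inequality therefore gives
\[
\mathcal E_{j_0}(k-2)\lessapprox K^{-2\kappa j_0}\mathcal E_{j_0}(k-1).
\]
Iterate up to level $l$ with $d=k-1$.

At level $l$, one has $F_{\theta,Q}=Ef_\theta$ and $\|\psi_QEf_\theta\|_q^2\lesssim\sigma^{(n+2)/p}\|\psi_QEf_\theta\|_2^2$, with $p=(k+1)/2$. The narrow levels together cost $O(K)$, and the others cost $O(K^{n(l-l_0)})$. This proves the lemma. \qed

\end{document}
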